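\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cov}{{L^2_{\rm cov}}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1. }}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}

\title[A short proof of the quenched invariance principle]{A short proof of the quenched invariance principle for random walks among degenerate conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the quenched invariance principle for the random walk among stationary ergodic conductances on $\Z^d$. Bella and Sch\"affner obtained this result by Moser iteration when the conductances are in $L^p$ and their inverses in $L^q$, with $\frac1p+\frac1q<\frac2{d-1}$. Our argument uses no elliptic regularity theory and needs only $p=q=1$, in every dimension. We split the corrector into a function with small Lipschitz constant and a stationary function of finite energy, and we show that the latter is $o(\sqrt t)$ along almost every path of the walk.

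\medskip

\noindent
{\bf Keywords:} Random conductance model, quenched invariance principle, corrector, Lipschitz approximation, time reversal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model and the main result}

Let $d\geq1$, let $\cN:=\{\pm e_1,\dots,\pm e_d\}$, and let $\mathbb B^d$ be the set of bonds $\{x,x+z\}$ with $x\in\Z^d$ and $z\in\cN$. An \textit{environment} is an element $\omega$ of $\Omega:=(0,\infty)^{\mathbb B^d}$, and $\omega(x,y)=\omega(y,x)$ is the \textit{conductance} that it assigns to the bond $\{x,y\}$. The lattice acts on $\Omega$ by the shifts
\begin{equation*}
(\tau_a\omega)(x,y):=\omega(x+a,y+a),\qquad a\in\Z^d.
\end{equation*}
We fix a probability measure $\mathbb P$ on the product $\sigma$-algebra of $\Omega$, with expectation $\mathbb E$.

Given $\omega$, the \textit{variable speed random walk} $X=(X_t)_{t\geq0}$ jumps across each adjacent bond at a rate equal to its conductance. Its generator is
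\begin{equation*}
(\mathcal L^\omega u)(x):=\sum_{z\in\cN}\omega(x,x+z)\bigl(u(x+z)-u(x)\bigr),
\end{equation*}
its total jump rate at $x$ is $\mu^\omega(x):=\sum_{z\in\cN}\omega(x,x+z)$, and ${\bf P}_x^\omega$ is its law when started at $x$.

\begin{assumption}\label{ass}
The measure $\mathbb P$ has the following properties.
\begin{enumerate}[(i)]
\item (stationarity) Every shift $\tau_x$ preserves $\mathbb P$.
\item (ergodicity) An event that is invariant under all shifts has probability $0$ or $1$.
\item (first moments) $\mathbb E[\omega(0,z)]<\infty$ and $\mathbb E[\omega(0,z)^{-1}]<\infty$ for all $z\in\cN$.
\end{enumerate}
\end{assumption}

\begin{definition}
Write $X^{(n)}_t:=\frac1nX_{n^2t}$. The walk satisfies the \textit{quenched invariance principle}, or \textit{quenched functional central limit theorem} (QFCLT), with covariance matrix $\Sigma^2$ if the following holds for $\mathbb P$-a.e.\ $\omega$. For every $T>0$, the law of $X^{(n)}$ under ${\bf P}_0^\omega$ converges weakly on the Skorokhod space $D([0,T],\R^d)$ to the law of a Brownian motion with covariance matrix $\Sigma^2$, started at $0$.
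\end{definition}

\begin{theorem}[Quenched invariance principle]\label{T}
Under Assumption~\ref{ass}, the walk $X$ satisfies the QFCLT, and its covariance matrix $\Sigma^2$ is deterministic and nondegenerate.
\end{theorem}

Theorem~\ref{T} contains the main theorem of Bella and Sch\"affner \cite[Theorem~1]{BS20}. They reach the same conclusion for $d\geq3$, with (iii) replaced by the stronger condition
\begin{equation}\label{eq:pq}
\omega(0,z)\in L^p(\mathbb P),\quad \omega(0,z)^{-1}\in L^q(\mathbb P)\quad(z\in\cN),\qquad p,q\in(1,\infty],\quad\frac1p+\frac1q<\frac2{d-1}.
\end{equation}

\begin{remark}
The constant speed random walk, whose generator is $(\mu^\omega)^{-1}\mathcal L^\omega$, is a time change of $X$. By Theorem~\ref{T} and \cite[Remark~1.5]{ADS15}, it satisfies the QFCLT under Assumption~\ref{ass}, with covariance matrix $\mathbb E[\mu^\omega(0)]^{-1}\Sigma^2$.
\end{remark}

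The version of Theorem~\ref{T} with convergence in $\mathbb P$-probability goes back to \cite{KV86,DMFGW89}; see \cite{Biskup} for a survey. The quenched statement was proven for uniformly elliptic conductances in \cite{SS04}, and the i.i.d.\ case was completed in \cite{ABDH13}. For general ergodic environments, Biskup \cite{Biskup} proved Theorem~\ref{T} in dimension $d=2$. Barlow, Burdzy and Tim\'ar \cite{BBT16} showed by a planar example that moments of order less than one do not suffice. In higher dimensions, Andres, Deuschel and Slowik \cite{ADS15} obtained the QFCLT for $\frac1p+\frac1q<\frac2d$, and they suggested $p=q=1$ as the optimal condition. Biskup, Chen, Kumagai and Wang \cite{BCKW21} gave a second proof in the range $\frac1p+\frac1q<\frac2d$, which uses heat kernel bounds and allows long jumps. Ba and Mathieu \cite{BM15} treated diffusions in a periodic potential under integrability assumptions alone. Condition \eqref{eq:pq} is quoted as the best available one in the recent paper \cite{GQ26}, and we know of no earlier proof of Theorem~\ref{T} for $d\geq3$.

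\subsection{Strategy}

As in \cite{ADS15,BS20}, we start from the decomposition $X_t=M_t+\chi(\omega,X_t)$, where $\chi$ is the corrector and $M$ is a martingale. Two facts are standard under Assumption~\ref{ass}: the martingale satisfies the QFCLT, and the average of $|\chi|$ over the box of radius $n$ is $o(n)$. The difficulty is to show that $\chi(\omega,X_t)$ is negligible. In \cite{BS20} this is done by proving that the maximum of $|\chi|$ over the box is also $o(n)$. That proof combines Sobolev inequalities on boxes and on their boundaries, optimized cut-off functions, a Moser iteration, a second iteration that lowers the exponent, and a covering argument.

We replace all of this by two observations. The first, Proposition~\ref{P:lip}, is that for every $\eps>0$ an explicit formula splits each component of the corrector as
\begin{equation}\label{eq:split}
\chi_j(\omega,x)=h(\omega,x)+\psi(\tau_x\omega),\qquad\mbox{where $h(\omega,\cdot)$ is $\eps$-Lipschitz.}
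\end{equation}
The term $h$ contributes an error of at most $\eps|X_t|$ plus a constant. We have no moment bound for $\psi$. However, $h$ has bounded increments and the conductances are integrable, so $\psi$ inherits from $\chi_j$ a finite \textit{energy}
\begin{equation*}
\cE(\psi):=\mathbb E\biggl[\sum_{z\in\cN}\omega(0,z)\bigl(\psi(\tau_z\omega)-\psi(\omega)\bigr)^2\biggr].
\end{equation*}
The second observation is that finite energy is enough.

\begin{theorem}\label{T:energy}
Suppose that Assumption~\ref{ass} holds, and let $\psi:\Omega\to\R$ be measurable with $\cE(\psi)<\infty$. Then for $\mathbb P$-a.e.\ $\omega$
\begin{equation*}
\lim_{T\to\infty}\frac1{\sqrt T}\sup_{t\leq T}|\psi(\tau_{X_t}\omega)|=0\qquad\mbox{${\bf P}_0^\omega$-a.s.}
\end{equation*}
\end{theorem}

To prove this we bound the probability that $|\psi|$ climbs from $\delta2^k$ to $\delta2^{k+1}$ before time $4^k$ by a multiple of the energy that $\psi$ has between these two levels. Different scales use disjoint ranges of levels. The probabilities are therefore summable, and the Borel--Cantelli lemma gives an almost sure statement.

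\begin{remark}
The tools behind both steps are classical. The formula for $h$ is a variant of McShane's extension formula \cite{McShane}, and \eqref{eq:split} is a stationary analogue of the Lipschitz truncation of Sobolev functions, see \cite{AF84}. For a single transformation, the idea of making a cocycle bounded by subtracting a measurable coboundary is known from ergodic theory, see \cite{Kochergin}. The proof of Theorem~\ref{T:energy} combines the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ88} with the dyadic truncation from Maz'ya's capacitary inequality \cite{Mazya}. For functions of finite energy along transient walks, compare \cite{ALP99}.
\end{remark}

\begin{remark}
We control the corrector only along the path of the walk. This approach was taken in the periodic setting in \cite{BM15} and was proposed for the present model in \cite[Section~2.4]{BCKW21}. It does not reprove the local boundedness estimate of \cite{BS20} or the everywhere sublinearity of $\chi$ under \eqref{eq:pq}. The latter can fail under Assumption~\ref{ass} when $d\geq3$, see \cite[Section~2.2]{BCKW21}.
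\end{remark}

\subsection{Notation}

\begin{itemize}
\item (boxes and averages) On $\R^d$ we use the norm $|x|:=\max_i|x_i|$. For $y\in\Z^d$ and $n\in\mathbb N_0:=\{0,1,\dots\}$, let $B(y,n):=\{x\in\Z^d\,:\,|x-y|\leq n\}$ and $B(n):=B(0,n)$. Note that $|B(2n)|\leq2^d|B(n)|$. For a box $B$ and $u:\Z^d\to\R$ we write
\begin{equation*}
(u)_B:=\frac1{|B|}\sum_{x\in B}u(x),\qquad\|u\|_{\underline L^1(B)}:=(|u|)_B.
\end{equation*}
\item (environment process) We set $\omega_t:=\tau_{X_t}\omega$. The joint law $\mathbb P(d\omega)\,{\bf P}_0^\omega(dX)$ of the environment and the walk is denoted by ${\bf P}$, and its expectation by ${\bf E}$. By Fubini's theorem, an event holds ${\bf P}$-a.s.\ if and only if it holds ${\bf P}_0^\omega$-a.s.\ for $\mathbb P$-a.e.\ $\omega$.
\item (Dynkin's formula) If $X$ does not explode, then for every $u:\Z^d\to\R$ the process
\begin{equation}\label{eq:dynkin}
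N_t:=u(X_t)-u(X_0)-\int_0^t(\mathcal L^\omega u)(X_s)\,ds
\end{equation}
is a locally square integrable martingale under ${\bf P}_0^\omega$, localized by the exit times from the boxes $B(n)$. Its predictable quadratic variation is
\begin{equation}\label{eq:bracket}
\langle N\rangle_t=\int_0^t\sum_{z\in\cN}\omega_s(0,z)\bigl(u(X_s+z)-u(X_s)\bigr)^2\,ds.
\end{equation}
\end{itemize}

\section{The quenched invariance principle}

Here we deduce Theorem~\ref{T} from Theorem~\ref{T:energy}, which is proven in Section~\ref{sec:energy}. Assumption~\ref{ass} is in force from now on.

\subsection{The corrector and the martingale part}

We use the construction of the corrector by projection, as in \cite{MP07,Biskup,ADS15}.

\begin{definition}
A \textit{cocycle} is a measurable map $\Psi:\Omega\times\Z^d\to\R$ such that for $\mathbb P$-a.e.\ $\omega$
\begin{equation}\label{eq:cocycle}
\Psi(\tau_x\omega,y)=\Psi(\omega,x+y)-\Psi(\omega,x)\qquad\mbox{for all $x,y\in\Z^d$}.
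\end{equation}
The space $\cov$ consists of the cocycles, up to $\mathbb P$-null sets, with
\begin{equation*}
\|\Psi\|_\cov^2:=\mathbb E\biggl[\sum_{z\in\cN}\omega(0,z)\Psi(\omega,z)^2\biggr]<\infty.
\end{equation*}
\end{definition}

A cocycle vanishes at $x=0$, and it is recovered from its values on $\cN$ by summing along paths. Since \eqref{eq:cocycle} is preserved by almost sure limits, $\cov$ is a Hilbert space. Every measurable $f:\Omega\to\R$ defines a cocycle
\begin{equation*}
Df(\omega,x):=f(\tau_x\omega)-f(\omega),\qquad\mbox{with}\quad\|Df\|_\cov^2=\cE(f).
\end{equation*}
Because $\mathbb E[\mu^\omega(0)]<\infty$, the space $\cov$ contains $Df$ for bounded $f$, as well as the coordinates $\Pi_j(\omega,x):=x_j$. Let $\chi_j$ be the orthogonal projection of $\Pi_j$ onto the closure of $\{Df\,:\,f\mbox{ bounded and measurable}\}$. We set
\begin{equation*}
\chi:=(\chi_1,\dots,\chi_d),\qquad\Phi(\omega,x):=x-\chi(\omega,x),\qquad M_t:=\Phi(\omega,X_t),\qquad M_t^{(n)}:=\tfrac1nM_{n^2t}.
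\end{equation*}

\begin{proposition}[cf.\ \cite{ADS15}]\label{P:standard}
The following statements hold.
\begin{enumerate}[(i)]
\item (environment process) Under ${\bf P}$, the walk a.s.\ does not explode, and $(\omega_t)_{t\geq0}$ is a stationary, reversible and ergodic Markov process.
\item (QFCLT for $M$) The process $M$ satisfies the QFCLT with a deterministic nondegenerate covariance matrix $\Sigma^2$.
\item (sublinearity on average) For $\mathbb P$-a.e.\ $\omega$ and all $j\in\{1,\dots,d\}$,
\begin{equation}\label{eq:l1}
\lim_{n\to\infty}\frac1n\|\chi_j(\omega,\cdot)\|_{\underline L^1(B(n))}=0.
\end{equation}
\end{enumerate}
\end{proposition}

These facts can be found in \cite[Lemma~2.4, Propositions~2.5 and~2.9]{ADS15}, and (ii) and (iii) are also the starting point of \cite{BS20}. For completeness we prove all three in Appendix~\ref{sec:appendix}.

\subsection{Lipschitz approximation of the corrector}

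Sublinearity on average gives a bound at every point, once a suitable stationary function has been subtracted.

\begin{proposition}\label{P:lip}
For every $\eps>0$ and $j\in\{1,\dots,d\}$ there is a measurable $\psi:\Omega\to\R$ with $\cE(\psi)<\infty$ such that for $\mathbb P$-a.e.\ $\omega$
\begin{equation}\label{eq:lip}
|\chi_j(\omega,x)-D\psi(\omega,x)|\leq\eps|x|\qquad\mbox{for all $x\in\Z^d$}.
\end{equation}
\end{proposition}

\begin{proof}
Define a measurable function $h:\Omega\times\Z^d\to[-\infty,\infty]$ by
\begin{equation}\label{def:h}
h(\omega,x):=\inf_{y\in\Z^d}\,\sup_{n\in\mathbb N_0}\Bigl\{(\chi_j(\omega,\cdot))_{B(y,n)}-\frac\eps2n+\eps|x-y|\Bigr\}.
\end{equation}
Set $\psi(\omega):=-h(\omega,0)$ if this value is finite, and $\psi(\omega):=0$ otherwise. Fix an $\omega$ at which $\chi_j$ satisfies \eqref{eq:cocycle} and \eqref{eq:l1}.

\step 1 The function $h(\omega,\cdot)$ is finite and $\eps$-Lipschitz.

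If $|y|\leq n$, then $B(y,n)\subset B(2n)$. Hence, by \eqref{eq:l1}, there is $K=K(\omega,\eps)<\infty$ such that
\begin{equation*}
\bigl|(\chi_j(\omega,\cdot))_{B(y,n)}\bigr|\leq2^d\|\chi_j(\omega,\cdot)\|_{\underline L^1(B(2n))}\leq\frac\eps2n+K\qquad\mbox{whenever $|y|\leq n$}.
\end{equation*}
Choosing $y=0$ in \eqref{def:h} gives $h(\omega,0)\leq K$. Choosing $n=|y|$ for each $y$ gives $h(\omega,0)\geq-K$. The triangle inequality yields $h(\omega,x)\leq h(\omega,x')+\eps|x-x'|$ for all $x,x'\in\Z^d$, and the claim follows.

\step 2 Conclusion.

By \eqref{eq:cocycle} we have $(\chi_j(\tau_x\omega,\cdot))_{B(y,n)}=(\chi_j(\omega,\cdot))_{B(x+y,n)}-\chi_j(\omega,x)$. Inserting this into \eqref{def:h}, we get
\begin{equation*}
h(\tau_x\omega,0)=h(\omega,x)-\chi_j(\omega,x),
\end{equation*}
which is \eqref{eq:split}. Thus $\chi_j(\omega,x)-D\psi(\omega,x)=h(\omega,x)-h(\omega,0)$, and \eqref{eq:lip} follows from Step~1. Finally, \eqref{eq:lip} for $x\in\cN$ shows that
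\begin{equation*}
\cE(\psi)^\frac12=\|D\psi\|_\cov\leq\|\chi_j\|_\cov+\eps\,\mathbb E[\mu^\omega(0)]^\frac12<\infty.\qedhere
\end{equation*}
\end{proof}

\subsection{Proof of Theorem~\ref{T}}

\begin{proposition}\label{P:path}
For $\mathbb P$-a.e.\ $\omega$ and every $T>0$,
\begin{equation*}
\sup_{t\leq T}|X_t^{(n)}-M_t^{(n)}|\to0\quad\mbox{in ${\bf P}_0^\omega$-probability as $n\to\infty$}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $\eps\in\{\frac12,\frac13,\dots\}$, and let $\psi_1,\dots,\psi_d$ be the functions that Proposition~\ref{P:lip} associates with $\chi_1,\dots,\chi_d$. With $R_t:=\max_j|\psi_j(\omega_t)-\psi_j(\omega_0)|$, estimate \eqref{eq:lip} gives
\begin{equation*}
|X_t-M_t|=|\chi(\omega,X_t)|\leq\eps|X_t|+R_t\leq\eps|M_t|+\tfrac12|X_t-M_t|+R_t.
\end{equation*}
We absorb the middle term and rescale to obtain
\begin{equation*}
\sup_{t\leq T}|X_t^{(n)}-M_t^{(n)}|\leq2\eps\sup_{t\leq T}|M_t^{(n)}|+\frac2n\sup_{t\leq n^2T}R_t.
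\end{equation*}
By Theorem~\ref{T:energy}, the last term tends to zero ${\bf P}_0^\omega$-a.s.\ for all $\omega$ outside a null set. This set can be chosen independently of $T$ and of the countably many values of $\eps$. For such $\omega$ and every $\delta>0$,
\begin{equation*}
\limsup_{n\to\infty}{\bf P}_0^\omega\Bigl[\sup_{t\leq T}|X_t^{(n)}-M_t^{(n)}|>\delta\Bigr]\leq\sup_n{\bf P}_0^\omega\Bigl[\sup_{t\leq T}|M_t^{(n)}|>\frac\delta{4\eps}\Bigr].
\end{equation*}
By Proposition~\ref{P:standard}(ii), the sequence $\sup_{t\leq T}|M_t^{(n)}|$ is tight under ${\bf P}_0^\omega$ for $\mathbb P$-a.e.\ $\omega$ and all $T$. So the right-hand side vanishes as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T}]
The uniform distance dominates the Skorokhod distance. By Proposition~\ref{P:path}, the QFCLT for $M$ from Proposition~\ref{P:standard}(ii) therefore carries over to $X$, with the same covariance matrix.
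\end{proof}

\section{Functions of finite energy along the walk}\label{sec:energy}

The only part of the previous section that we use here is Proposition~\ref{P:standard}(i).

\subsection{An auxiliary lemma}

The following maximal inequality is a well-known consequence of the Lyons--Zheng decomposition \cite{LZ88}.

\begin{lemma}\label{L:max}
For every bounded measurable $f:\Omega\to\R$ and every $T>0$,
\begin{equation*}
{\bf E}\Bigl[\sup_{t\leq T}|f(\omega_t)-f(\omega_0)|^2\Bigr]\leq9\,T\,\cE(f).
\end{equation*}
\end{lemma}

\begin{proof}
Set $Lf(\omega):=\sum_{z\in\cN}\omega(0,z)Df(\omega,z)$. For $u(x)=f(\tau_x\omega)$, the local martingale \eqref{eq:dynkin} is
\begin{equation*}
N_t=f(\omega_t)-f(\omega_0)-\int_0^tLf(\omega_s)\,ds.
\end{equation*}
Apply Doob's inequality under ${\bf P}_0^\omega$ and integrate over $\omega$. By \eqref{eq:bracket} and the stationarity of $(\omega_t)$,
\begin{equation}\label{eq:doob}
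{\bf E}\Bigl[\sup_{t\leq T}N_t^2\Bigr]\leq4\,{\bf E}[\langle N\rangle_T]=4\,T\,\cE(f).
\end{equation}
Define $\hat N$ by the same formula as $N$, with the path $(\omega_t)_{t\leq T}$ replaced by the right-continuous version of $(\omega_{T-t})_{t\leq T}$. By reversibility the two paths have the same law under ${\bf P}$, so $\hat N$ also satisfies \eqref{eq:doob}. Almost surely, $X$ has finitely many jumps in $[0,T]$ and none at $T$. If $t\in[0,T]$ is not a jump time, then
\begin{equation*}
\hat N_{T-t}-\hat N_T=f(\omega_t)-f(\omega_0)+\int_0^tLf(\omega_s)\,ds.
\end{equation*}
Adding $N_t$ cancels the integral and gives $2(f(\omega_t)-f(\omega_0))=N_t+\hat N_{T-t}-\hat N_T$. By right-continuity,
\begin{equation*}
\sup_{t\leq T}|f(\omega_t)-f(\omega_0)|\leq\frac12\sup_{t\leq T}|N_t|+\sup_{t\leq T}|\hat N_t|.
\end{equation*}
By \eqref{eq:doob}, the right-hand side has norm at most $3\sqrt{T\cE(f)}$ in $L^2({\bf P})$.
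\end{proof}

\subsection{Proof of Theorem~\ref{T:energy}}

\begin{proof}
Fix $\delta>0$. For $k\in\mathbb N_0$ set
\begin{equation*}
a_k:=\delta2^k,\qquad f_k:=\min\bigl\{(|\psi|-a_k)_+,\,a_k\bigr\}.
\end{equation*}

\step 1 We claim that
\begin{equation}\label{eq:sum}
\sum_{k=0}^\infty\cE(f_k)\leq\cE(\psi).
\end{equation}
Indeed, $|Df_k(\omega,z)|$ is the length of the part of $[a_k,a_{k+1})$ that lies between $|\psi(\omega)|$ and $|\psi(\tau_z\omega)|$. These intervals are disjoint, so $\sum_k|Df_k|\leq|D\psi|$. Hence $\sum_k|Df_k|^2\leq|D\psi|^2$, which gives \eqref{eq:sum}.

\step 2 Conclusion.

Chebyshev's inequality, Lemma~\ref{L:max} and \eqref{eq:sum} yield
\begin{equation*}
\sum_{k=0}^\infty{\bf P}\Bigl[\sup_{t\leq4^k}|f_k(\omega_t)-f_k(\omega_0)|\geq a_k\Bigr]\leq\sum_{k=0}^\infty\frac{9\cdot4^k}{a_k^2}\,\cE(f_k)\leq\frac9{\delta^2}\,\cE(\psi)<\infty.
\end{equation*}
By the Borel--Cantelli lemma, ${\bf P}$-a.s.\ only finitely many of these events occur. Moreover, $f_k(\omega_0)=0$ for large $k$, because $\psi(\omega_0)$ is finite. Thus ${\bf P}$-a.s., for all large $k$ and all $t\leq4^k$, we have $f_k(\omega_t)<a_k$, which means that $|\psi(\omega_t)|<2a_k$. If $4^{k-1}<T\leq4^k$, then $2a_k\leq4\delta\sqrt T$. Therefore
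\begin{equation*}
\limsup_{T\to\infty}\frac1{\sqrt T}\sup_{t\leq T}|\psi(\omega_t)|\leq4\delta\qquad\mbox{${\bf P}$-a.s.}
\end{equation*}
We let $\delta\to0$ along a sequence and apply Fubini's theorem.
\end{proof}

\appendix

\section{Standard facts on the corrector and the martingale}\label{sec:appendix}

The arguments in this appendix are not new; compare \cite{DMFGW89,MP07,Biskup,ADS15}. Besides Birkhoff's theorem, they rely on two textbook results.

\begin{itemize}
\item (spatial ergodic theorem, \cite[Chapter~6]{Krengel}) If $g\in L^1(\mathbb P)$, then $|B(n)|^{-1}\sum_{x\in B(n)}g(\tau_x\omega)\to\mathbb E[g]$ for $\mathbb P$-a.e.\ $\omega$.
\item (martingale invariance principle, \cite[Section~VIII.3]{JS03}; see also \cite[Theorem~5.1(a)]{Helland}) Let $N^n$ be $\R^d$-valued, c\`adl\`ag, locally square integrable martingales with $N_0^n=0$, and let $\Sigma^2$ be a deterministic matrix. Suppose that for all $t,\delta>0$, the matrix $\langle N^n\rangle_t$ converges in probability to $t\Sigma^2$, and the compensator of $\sum_{s\leq t}|\Delta N_s^n|^2{\bf 1}_{\{|\Delta N_s^n|>\delta\}}$ converges in probability to $0$. Then $N^n$ converges in law, in the Skorokhod topology, to a Brownian motion with covariance matrix $\Sigma^2$.
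\end{itemize}

The integrability of $\omega^{-1}$ enters only through the Cauchy--Schwarz inequality
\begin{equation}\label{eq:cs}
\mathbb E\biggl[\sum_{z\in\cN}|\Psi(\omega,z)|\biggr]\leq\kappa\|\Psi\|_\cov,\qquad\kappa^2:=\mathbb E\biggl[\sum_{z\in\cN}\omega(0,z)^{-1}\biggr]<\infty.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P:standard}]
\step 1 Proof of (i).

Let $(Z_k)_{k\geq0}$ be the jump chain of $X$. Stationarity of $\mathbb P$ gives $\mathbb E[\sum_{z\in\cN}\omega(0,z)f(\tau_z\omega)]=\mathbb E[\mu^\omega(0)f(\omega)]$ for bounded $f$. Hence $(\tau_{Z_k}\omega)_k$ is stationary if $\omega$ has law $\mu^\omega(0)\mathbb P(d\omega)/\mathbb E[\mu^\omega(0)]$, and this law is equivalent to $\mathbb P$. By Poincar\'e recurrence, $\sum_k\mu^\omega(Z_k)^{-1}=\infty$ a.s., which rules out explosion.

The transition probabilities $p_t^\omega(x,y):={\bf P}_x^\omega[X_t=y]$ are symmetric in $x$ and $y$, are positive for $t>0$, and satisfy $p_t^{\tau_a\omega}(x,y)=p_t^\omega(x+a,y+a)$. So $(\omega_t)$ is a Markov process with semigroup $P_tf(\omega)=\sum_xp_t^\omega(0,x)f(\tau_x\omega)$. For bounded $f$ and $g$, shifting the term with index $x$ by $-x$ gives
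\begin{equation*}
\mathbb E[g\,P_tf]=\sum_{x\in\Z^d}\mathbb E\bigl[g(\tau_{-x}\omega)\,p_t^\omega(0,-x)\,f(\omega)\bigr]=\mathbb E[f\,P_tg].
\end{equation*}
This is reversibility, and the case $g=1$ is stationarity. If $P_1{\bf 1}_A={\bf 1}_A$ a.s., then by positivity of $p_1^\omega$ the event $A$ agrees up to a null set with the shift-invariant event $\bigcup_x\tau_x^{-1}A$. Thus $\mathbb P[A]\in\{0,1\}$, which proves ergodicity.

\step 2 Proof of (ii).

By \eqref{eq:cocycle} we have $\Phi_j(\tau_{-z}\omega,z)=-\Phi_j(\omega,-z)$. For bounded $f$, the orthogonality of $\Phi_j$ and $Df$ and the stationarity of $\mathbb P$ therefore give
\begin{equation*}
0=\mathbb E\biggl[\sum_{z\in\cN}\omega(0,z)\Phi_j(\omega,z)\bigl(f(\tau_z\omega)-f(\omega)\bigr)\biggr]=-2\,\mathbb E\biggl[f(\omega)\sum_{z\in\cN}\omega(0,z)\Phi_j(\omega,z)\biggr].
\end{equation*}
Hence the last sum vanishes a.s. By stationarity and \eqref{eq:cocycle}, $\mathcal L^\omega\Phi_j(\omega,\cdot)=0$ on $\Z^d$ for $\mathbb P$-a.e.\ $\omega$. By \eqref{eq:dynkin}, $M$ is then a locally square integrable martingale under ${\bf P}_0^\omega$. Set
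\begin{equation*}
\Gamma(\omega):=\sum_{z\in\cN}\omega(0,z)\,\Phi(\omega,z)\otimes\Phi(\omega,z),\qquad\gamma_K(\omega):=\sum_{z\in\cN}\omega(0,z)|\Phi(\omega,z)|^2{\bf 1}_{\{|\Phi(\omega,z)|>K\}}.
\end{equation*}
Both functions are integrable, and we define $\Sigma^2:=\mathbb E[\Gamma]$. By \eqref{eq:bracket}, part~(i) and Birkhoff's theorem, ${\bf P}$-a.s.\ for all $t>0$
\begin{equation*}
\langle M^{(n)}\rangle_t=\frac1{n^2}\int_0^{n^2t}\Gamma(\omega_s)\,ds\to t\Sigma^2.
\end{equation*}
The compensator of the sum of the squared jumps of $M^{(n)}$ of size greater than $\delta$ is $n^{-2}\int_0^{n^2t}\gamma_{\delta n}(\omega_s)\,ds$. Almost surely its upper limit is at most $t\,\mathbb E[\gamma_K]$ for every $K\in\mathbb N$, so it tends to zero. Thus the martingale invariance principle applies under ${\bf P}_0^\omega$ for $\mathbb P$-a.e.\ $\omega$.

For bounded $f$ we have $\mathbb E[Df(\omega,z)]=0$. By \eqref{eq:cs} the same holds for $\chi_j$, so $\mathbb E[\Phi(\omega,z)]=z$ for $z\in\cN$. Using \eqref{eq:cs} once more, we find for $\xi\in\R^d$
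\begin{equation*}
\sum_{z\in\cN}|\xi\cdot z|\leq\kappa\|\xi\cdot\Phi\|_\cov=\kappa\,(\xi\cdot\Sigma^2\xi)^\frac12.
\end{equation*}
Hence $\Sigma^2$ is nondegenerate.

\step 3 Proof of (iii).

Fix $\delta>0$. By the definition of $\chi_j$ and \eqref{eq:cs}, there is a bounded $f$ such that $\Psi:=\chi_j-Df$ and $g:=\sum_{z\in\cN}|\Psi(\cdot,z)|$ satisfy $\mathbb E[g]\leq\delta$. Write $u:=\Psi(\omega,\cdot)$, so that $g(\tau_x\omega)=\sum_{z\in\cN}|u(x+z)-u(x)|$. Join each ordered pair of points of $B(n)$ by the path that adjusts the coordinates one after the other. Each bond lies on at most $(2n+1)^{d+1}$ of these paths, which gives the Poincar\'e inequality
\begin{equation*}
\|u-(u)_{B(n)}\|_{\underline L^1(B(n))}\leq\frac1{|B(n)|^2}\sum_{x,y\in B(n)}|u(x)-u(y)|\leq\frac{2n+1}{|B(n)|}\sum_{x\in B(n)}g(\tau_x\omega).
\end{equation*}
By the spatial ergodic theorem, the right-hand side is a.s.\ at most $3\delta n$ for large $n$. In particular, $|(u)_{B(2^{k-1})}-(u)_{B(2^k)}|\leq3\delta\,2^{d+k}$ for large $k$. Summing over $k$ gives $\limsup_k2^{-k}|(u)_{B(2^k)}|\leq3\delta\,2^{d+1}$, and therefore
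\begin{equation*}
\limsup_{k\to\infty}2^{-k}\|u\|_{\underline L^1(B(2^k))}\leq3\delta\,(1+2^{d+1}).
\end{equation*}
Since $Df$ is bounded, the same estimate holds with $\chi_j(\omega,\cdot)$ in place of $u$. Letting $\delta\to0$ along a sequence proves \eqref{eq:l1} along $n=2^k$. The general case follows from $\|\cdot\|_{\underline L^1(B(n))}\leq2^d\|\cdot\|_{\underline L^1(B(2^k))}$ for $2^{k-1}<n\leq2^k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF84} E.~Acerbi and N.~Fusco, Semicontinuity problems in the calculus of variations. \textit{Arch. Rational Mech. Anal.} \textbf{86} (1984), 125--145.

\bibitem{ALP99} A.~Ancona, R.~Lyons and Y.~Peres, Crossing estimates and convergence of Dirichlet functions along random walk and diffusion paths. \textit{Ann. Probab.} \textbf{27} (1999), 970--989.

\bibitem{ABDH13} S.~Andres, M.~T.~Barlow, J.-D.~Deuschel and B.~M.~Hambly, Invariance principle for the random conductance model. \textit{Probab. Theory Related Fields} \textbf{156} (2013), 535--580.

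\bibitem{ADS15} S.~Andres, J.-D.~Deuschel and M.~Slowik, Invariance principle for the random conductance model in a degenerate ergodic environment. \textit{Ann. Probab.} \textbf{43} (2015), 1866--1891.

\bibitem{BM15} M.~Ba and P.~Mathieu, A Sobolev inequality and the individual invariance principle for diffusions in a periodic potential. \textit{SIAM J. Math. Anal.} \textbf{47} (2015), 2022--2043.

\bibitem{BBT16} M.~Barlow, K.~Burdzy and \'A.~Tim\'ar, Comparison of quenched and annealed invariance principles for random conductance model. \textit{Probab. Theory Related Fields} \textbf{164} (2016), 741--770.

\bibitem{BS20} P.~Bella and M.~Sch\"affner, Quenched invariance principle for random walks among random degenerate conductances. \textit{Ann. Probab.} \textbf{48} (2020), 296--316; arXiv:1902.05793.

\bibitem{Biskup} M.~Biskup, Recent progress on the random conductance model. \textit{Probab. Surv.} \textbf{8} (2011), 294--373.

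\bibitem{BCKW21} M.~Biskup, X.~Chen, T.~Kumagai and J.~Wang, Quenched invariance principle for a class of random conductance models with long-range jumps. \textit{Probab. Theory Related Fields} \textbf{180} (2021), 847--889; arXiv:2004.01971.

\bibitem{DMFGW89} A.~De~Masi, P.~A.~Ferrari, S.~Goldstein and W.~D.~Wick, An invariance principle for reversible Markov processes. Applications to random motions in random environments. \textit{J. Statist. Phys.} \textbf{55} (1989), 787--855.

\bibitem{GQ26} A.~Gloria and S.~Qi, Moment bounds on correctors for the degenerate random conductance model. Preprint (2026), arXiv:2605.20115.

\bibitem{Helland} I.~S.~Helland, Central limit theorems for martingales with discrete or continuous time. \textit{Scand. J. Statist.} \textbf{9} (1982), 79--94.

\bibitem{JS03} J.~Jacod and A.~N.~Shiryaev, \textit{Limit Theorems for Stochastic Processes}, 2nd ed. Springer, Berlin, 2003.

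\bibitem{KV86} C.~Kipnis and S.~R.~S.~Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \textit{Comm. Math. Phys.} \textbf{104} (1986), 1--19.

\bibitem{Kochergin} A.~V.~Kochergin, On the homology of functions over dynamical systems. \textit{Dokl. Akad. Nauk SSSR} \textbf{231} (1976), 795--798.

\bibitem{Krengel} U.~Krengel, \textit{Ergodic Theorems}. De Gruyter, Berlin, 1985.

\bibitem{LZ88} T.~J.~Lyons and W.~A.~Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \textit{Ast\'erisque} \textbf{157--158} (1988), 249--271.

\bibitem{MP07} P.~Mathieu and A.~Piatnitski, Quenched invariance principles for random walks on percolation clusters. \textit{Proc. R. Soc. A} \textbf{463} (2007), 2287--2307.

\bibitem{Mazya} V.~Maz'ya, \textit{Sobolev Spaces with Applications to Elliptic Partial Differential Equations}, 2nd ed. Springer, Heidelberg, 2011.

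\bibitem{McShane} E.~J.~McShane, Extension of range of functions. \textit{Bull. Amer. Math. Soc.} \textbf{40} (1934), 837--842.

\bibitem{SS04} V.~Sidoravicius and A.-S.~Sznitman, Quenched invariance principles for walks on clusters of percolation or among random conductances. \textit{Probab. Theory Related Fields} \textbf{129} (2004), 219--244.

\end{thebibliography}

\end{document}
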